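\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Alt}{Alt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
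\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Maximal classes of qudit gates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The maximal non-universal classes of quantum gates on $d$-level systems are determined for every $d$. Apart from Clifford and local classes, a primitive class realizes, with a bounded number of ancillas, every gate that commutes with its symmetries. Every class is either universal on encoded qubits or consists of classically controlled Clifford and local gates.
\end{abstract}

\section{Introduction}

Let $V=\C^d$ with $d\ge2$. A qudit gate is a unitary map of some tensor power of $V$. Together with the scalars and the permutations of the tensor factors, a set of gates generates a closed subgroup $G_n$ of $\Un(V^{\ot n})$ for each $n$. The sequence $\cG=(G_n)$ is called a gate class. It is universal if $G_n=\Un(V^{\ot n})$ for all large $n$. The problem solved here is to list all the ways in which a class can fail to be universal.

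For classical gates this was done by Post \cite{Post} on two symbols and by Rosenberg \cite{Ros} on any finite alphabet. The quantum problem was raised for qubits in \cite{AGS,Aar}, and it is restated for arbitrary $d$ in \cite{KFG}. The classes of reversible bit operations \cite{AGS} and of qubit Clifford gates \cite{GS} have been listed. Gate sets that contain all one-qudit gates are treated in \cite{BB,BBN}, and the maximality of the Clifford groups in \cite{NRS}. For general finite gate sets, Ivanyos \cite{Iva} showed that universality is decidable by bounding the relevant $n$, and his bound was improved in \cite{KFG}. These tests do not say what the obstructions are.

The strategy has parallels with Kirschmer's classification of maximal finite symplectic matrix groups \cite{Kir}, which continues work of Nebe and Plesken \cite{NP}. There a maximal group is recovered from its invariant forms and lattices. It permutes the central primitive idempotents of the algebra spanned by a normal subgroup. For primitive groups this leaves few candidates for the generalized Fitting subgroup, and each candidate is then enlarged to its Bravais group. In the present paper the analysis of the generalized Fitting subgroup is adapted in Lemma \ref{fitting}, and the other steps have analogues for all the groups $G_n$ at once. The idempotents come from a commutative algebra attached to an invariant multilinear form. The outcome is that a primitive class which is neither local nor Clifford has no nondegenerate invariant forms except products of forms of degree two.

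Let $\T$ be the group of unitary scalars. The main result is the quantum counterpart of Rosenberg's theorem.

\paragraph*{Theorem A}
{\itshape Every non-universal gate class on $V$ lies in a maximal one. The maximal non-universal classes are exactly the following, where $G_n$ consists of all $g\in\Un(V^{\ot n})$ with the stated property and $p$ denotes a prime.}
\begin{center}
\begin{tabular}{c|p{4.7cm}|p{5.6cm}}
type & structure on $V$ & property of $g$\\ \hline
1 & a subspace $0\ne U\ne V$ & $gU^{\ot n}=U^{\ot n}$\\
2 & $V=V_1\perp\dots\perp V_q$ with $q\ge2$ summands of equal dimension & $g$ permutes the $V_{x_1}\ot\dots\ot V_{x_n}$\\
3 & $V=U_1\ot U_2$, $\dim U_j\ge2$ & $g=g_1\ot g_2$ with $g_j\in\Un(U_j^{\ot n})$\\
4 & $V=U^{\ot m}$, $m\ge1$, $\dim U\ge3$ & $g$ is a permutation of the $mn$ factors times some $g_1\ot\dots\ot g_{mn}$\\
5 & $V=(\C^p)^{\ot m}$ & $g$ normalizes the Pauli group\\
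6 & a unitary $u\notin\T$ with $u^p=1$ & $u^{\ot n}g\in\T gu^{\ot n}$\\
7 & an antiunitary $u$ with $u^2=\pm1$ & $u^{\ot n}g\in\T gu^{\ot n}$
\end{tabular}
\end{center}

The proof also determines what a non-universal primitive class generates. A \emph{symmetry} of $\cG$ is a unitary or antiunitary map $u$ of $V$ with $u^{\ot n}g\in\T gu^{\ot n}$ for all $n$ and all $g\in G_n$. A gate $h$ on $V^{\ot k}$ is said to commute with $u$ if it commutes with $u^{\ot k}$. Let $\delta\in V^{\ot d}$ be a real alternating unit vector, the \emph{singlet}. Then $h$ is \emph{realized with $\nu$ singlets} if some $g\in G_{k+\nu d}$ satisfies $g(v\ot\delta^{\ot\nu})=hv\ot\delta^{\ot\nu}$ for all $v$. The terms primitive, local and Clifford are explained in Definition \ref{defprim}.

\paragraph*{Theorem B}
{\itshape Let $\cG$ be primitive and neither local nor Clifford.
\begin{enumerate}
\item There is a number $\nu$ such that every gate, of any arity, that commutes with all symmetries of $\cG$ is realized with $\nu$ singlets.
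\item An arbitrary gate $h$ is realized with some number of singlets if and only if $h\ot g$ commutes with all symmetries for some gate $g$ of $\cG$.
\end{enumerate}}

For $d\ge3$ an imprimitive class may combine classical and quantum parts. Roughly speaking, a class is \emph{tame} if its gates perform a classical reversible computation which controls Clifford gates on some tensor factors and local gates on the others (Definition \ref{deftame}). It is \emph{encoded universal} if it induces all unitary maps on qubits stored in blocks of fixed length (Definition \ref{defenc}).

\paragraph*{Theorem C}
{\itshape For every $d$, each gate class on $\C^d$ is either tame or encoded universal, and not both. In particular, $\cG$ is tame if all the groups $G_n/\T$ are finite.}

\medskip
The subclasses of the tame classes are not enumerated here, and no explicit value of $\nu$ is given. The three theorems depend on the classification of finite simple groups through a result of Guralnick and Tiep \cite{GT}. The use of that result for gate sets, and the polynomial ideal of Section \ref{secideal}, are due to Ivanyos \cite{Iva}. The commutative algebra mentioned above is a variant of Harrison's center of a form \cite{Har}. Rains \cite{Rai} used reduced states to show that the automorphisms of certain quantum codes are Clifford gates. Statements like Theorem B for particular symmetric gate sets can be found in \cite{Mar,HLM}, and the encoding into singlets is familiar from \cite{KBLW}.

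Section \ref{secdef} introduces gate classes and their invariant forms. Section \ref{secprim} draws the consequences of primitivity. Section \ref{secbrav} recovers the groups from their forms and proves Theorem B. Theorem A is proved in Section \ref{secmax}. Finally, Section \ref{secimp} reduces arbitrary classes to primitive ones, which gives Theorem C.

\section{Definitions and first properties}\label{secdef}

Throughout, $M=\End(V)$. Subalgebras of $M$ are assumed to contain $1$ and to be closed under adjoints, and all identifications of Hilbert spaces are unitary. For $F\subseteq M$, the copy of $F$ in the $i$-th factor of $M^{\ot n}$ is denoted by $F_{(i)}$. The \emph{Pauli group} of $(\C^p)^{\ot m}$ is generated by $\T$ and, on each factor, the cyclic shift and $\mathrm{diag}(1,\zeta_p,\dots,\zeta_p^{p-1})$. It is the central product of $\T$ and an extraspecial group $p^{1+2m}$.

\begin{definition}
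A \emph{gate class} $\cG$ on $V$ is a sequence of closed groups $G_n\le\Un(V^{\ot n})$, $n\ge1$, such that $G_n$ contains $\T$ and $S_n$, and $G_n\ot1\le G_{n+1}$.
\begin{enumerate}
\item A subspace $U\le V$ is \emph{invariant} if $G_n$ stabilizes $U^{\ot n}$ for all $n$. A subalgebra $A\le M$ is \emph{invariant} if $G_n$ normalizes $A^{\ot n}$ for all $n$.
\item A \emph{form} of degree $r$ is a nonzero element $T$ of a tensor product of $r$ spaces, its \emph{legs}, each of which is $V$ or $\bar V$. An element $g\in G_n$ acts on the $r$ legs of $T^{\ot n}$ as $g$ or $\bar g$ respectively. The form is \emph{invariant} if $T^{\ot n}$ is an eigenvector of $G_n$ for all $n$.
\item For a set $J$ of legs, $\rho_J$ is the partial trace of $TT^*/\|T\|^2$ over the legs outside $J$. The form is \emph{nondegenerate} if $\rho_j$ is invertible for each leg $j$. Equivalently, $T$ has rank $d$ when it is written as a matrix whose rows are indexed by any one leg.
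\end{enumerate}
\end{definition}

The center and the centralizer of an invariant subalgebra are invariant, and so is the algebra generated by several invariant subalgebras. The inclusion of $S_n$ does not affect universality. Indeed, the scalars and the given gates, applied to arbitrary ordered tuples of factors, generate a closed normal subgroup of finite index in $G_n$.

\begin{lemma}\label{basic}
Let $T$ be an invariant form.
\begin{enumerate}
\item The form $\bar T$ is invariant. If $T=T'\ot T''$ then $T'$ and $T''$ are invariant.
\item $\rho_J^{\ot n}$ commutes with the action of $G_n$ on the legs in $J$.
\item If $T$ is degenerate then there is an invariant subspace $0\ne U\ne V$.
\item If $T$ is nondegenerate of degree $2$ then $T^{\ot n}$ is fixed by each $x\in\Un(V^{\ot n})$ that commutes with all symmetries of $\cG$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two parts follow from the definitions. For the third, take the image of a singular $\rho_j$ or its complex conjugate.

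In the last part, $T$ corresponds to an invertible linear or antilinear map $t$ of $V$ with $t^{\ot n}g\in\T gt^{\ot n}$ for all $g\in G_n$, and it must be shown that $x$ commutes with $t^{\ot n}$. Write $t=cu$ with $c=(tt^*)^{1/2}$. Then $c^{\ot n}$ commutes with $G_n$ for all $n$. Hence $u$ and all $c^{is}$ with $s\in\R$ are symmetries. So $x$ commutes with $u^{\ot n}$ and with $c^{\ot n}$.
\end{proof}

\begin{definition}\label{defenc}
The class $\cG$ is \emph{encoded universal} if there is a subspace $\C^2\ot R\le V^{\ot m}$, for some $m$ and some Hilbert space $R\ne0$, with the following property. For all $n$ and all $y\in\Un((\C^2)^{\ot n})$, some element of $G_{mn}$ stabilizes $(\C^2)^{\ot n}\ot R^{\ot n}$ and acts on it as $y\ot y'$ for some $y'$.
\end{definition}

A compact subgroup of $\Un(W)$ is the intersection of $\Un(W)$ with its Zariski closure, and this closure is reductive. So \cite[Theorem 1.4]{GT} contains the following statement.

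\begin{theorem}[Guralnick and Tiep]\label{GT}
Let $W$ be a complex Hilbert space of finite dimension at least $7$, and let $\Gamma$ be $\GL(W)$, $\Or(W)$ or $\Sp(W)$. If a compact group $H\le\Gamma\cap\Un(W)$ satisfies $\End_H(W^{\ot4})=\End_\Gamma(W^{\ot4})$, then $H$ contains $[\Gamma,\Gamma]\cap\Un(W)$.
\end{theorem}

\section{Primitivity}\label{secprim}

\begin{definition}\label{defprim}
The class $\cG$ is \emph{primitive} if $\C$ and $M$ are its only invariant subalgebras. It is \emph{Clifford} if it lies in a class of type 5. It is \emph{local} if its gates have the property of type 4 for some decomposition $V=U^{\ot m}$, where now $\dim U=2$ is allowed.
\end{definition}

\subsection{Normalized subgroups}

In this subsection $\cG$ is primitive and $G_n$ acts on $M^{\ot n}$ by conjugation. Each hypothesis on $G_n$ is made for all $n$.

\begin{lemma}\label{local}
The class $\cG$ is local in each of the following cases.
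\begin{enumerate}
\item There are pairwise commuting subalgebras $A_1,\dots,A_m\ne\C$, $m\ge1$, such that $G_n$ permutes the algebras $(A_j)_{(i)}$.
\item There is a subspace $F\not\subseteq\C$ of $M$ such that $G_n$ stabilizes $\sum_iF_{(i)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first case the $A_j$ generate an invariant subalgebra, which must be $M$. Hence $V=U_1\ot\dots\ot U_m$ with $A_j=\End(U_j)$. The $A_j$ of any given dimension also generate an invariant subalgebra, so all $U_j$ have the same dimension. After multiplication by a permutation of the $mn$ factors, an element of $G_n$ normalizes each $(A_j)_{(i)}$. It is then a tensor product.

In the second case one may replace $F$ by its projection to $\fsl(V)$, then by $F+F^*$, and then by the Lie algebra $\fg$ which this space generates. The associative algebra generated by $\fg$ is invariant, so $\fg$ acts irreducibly. Thus $\fg$ is the complexification of a compact semisimple Lie algebra. Now $G_n$ permutes the simple ideals of $\bigoplus_i\fg_{(i)}$. So the first case applies to the algebras generated by the simple ideals of $\fg$.
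\end{proof}

For a group $P$ with $\T\le P\le\Un(V)$ put $P^{\ot n}=\{a_1\ot\dots\ot a_n\mid a_i\in P\}$. The next lemma takes the place of the analysis of the generalized Fitting subgroup in \cite[Section 3]{Kir}.

\begin{lemma}\label{fitting}
Let $P\le\Un(V)$ be a closed group that properly contains $\T$. If $G_n$ normalizes $P^{\ot n}$ then $\cG$ is local or Clifford.
\end{lemma}
\begin{proof}
If $\dim P>1$, apply Lemma \ref{local}(2) to the complexified Lie algebra of $P$. Otherwise $Q=P/\T$ is finite and $G_n$ acts on $P^{\ot n}/\T\cong Q^n$.

Suppose $O_p(Q)\ne1$ for some prime $p$. The characteristic subgroup $\Omega_1(Z(O_p(Q^n)))$ is the $n$-th power of $\Omega_1(Z(O_p(Q)))$. So one may assume that $Q$ is elementary abelian. The center of $P$ spans a commutative invariant subalgebra, and therefore it equals $\T$. Thus $P$ is the central product of $\T$ and an extraspecial group. It spans an invariant subalgebra, so it acts irreducibly. Such a group has only one irreducible representation in which $\T$ acts naturally. Hence $P$ is a Pauli group and $\cG$ is Clifford.

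Suppose now that the Fitting subgroup of $Q$ is trivial. Then one may replace $Q$ by $F^*(Q)$, which is a direct product of nonabelian simple groups $Q_j$. Let $P_j\le P$ be the preimage of $Q_j$. For $j\ne k$ the commutator induces a bimultiplicative map $Q_j\times Q_k\to\T$, which must be trivial. Since $G_n$ permutes the simple factors of $Q^n$, Lemma \ref{local}(1) applies to the linear spans of the $P_j$.
\end{proof}

\begin{lemma}\label{decomp}
Let $M=W_0\oplus W_1\oplus\dots\oplus W_\ell$ with nonzero subspaces $W_\alpha$ and $W_0=\C$. If $G_n$ permutes the summands $W_{\alpha_1}\ot\dots\ot W_{\alpha_n}$ of $M^{\ot n}$ then $\cG$ is local or Clifford.
\end{lemma}
\begin{proof}
Let $s=\min_{\alpha\ge1}\dim W_\alpha$. If $s>1$, let $F$ be the sum of the $W_\alpha$ of dimension $s$. The summands of $M^{\ot n}$ of dimension $s$ add up to $\sum_iF_{(i)}$, so $\cG$ is local.

Let $s=1$, and let $\Omega$ be the set of all $a\in M$ of operator norm $1$ that span some $W_\alpha$. Then $\T\subsetneq\Omega$, and $G_n$ permutes the products $a_1\ot\dots\ot a_n$ with $a_i\in\Omega$. If all elements of $\Omega$ are unitary, Lemma \ref{fitting} applies to the closed group they generate.

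Otherwise let $\pi(a)\ne0$ be the orthogonal projection onto the fixed space of $a^*a$. Then $G_n$ permutes the projections $\pi(a_1\ot\dots\ot a_n)=\pi(a_1)\ot\dots\ot\pi(a_n)$. Let $e<d$ be the largest rank of a projection $\pi(a)\ne1$ with $a\in\Omega$. A product as above has rank $ed^{n-1}$ if and only if one factor has rank $e$ and all others equal $1$. So Lemma \ref{local}(2) applies to the span of the $\pi(a)$ of rank $e$.
\end{proof}

\subsection{The invariant forms}

\begin{theorem}\label{forms}
Let $\cG$ be primitive and neither local nor Clifford. Then each nondegenerate invariant form $T$ is, up to the order of its legs, a tensor product of nondegenerate invariant forms of degree $2$.
\end{theorem}
\begin{proof}
Since $TT^*$ has rank $1$ and the $\rho_j$ are invertible, there is a set $J$ of legs with $\rho_J\ne\bigotimes_{j\in J}\rho_j$. Choose a minimal one, say $J=\{1,\dots,r\}$. Then $r\ge2$. It will be shown that $r=2$ and that $\rho_J$ has rank $1$. Then $T$ has a tensor factor of degree $2$, and the theorem follows by induction from Lemma \ref{basic}(1).

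\emph{Step 1: an injective map.}
After conjugating $T$ if necessary, leg $1$ is $\bar V$. Let $V'$ be the product of the legs $2,\dots,r$, and put $\tau=\bar\rho_1$ and $\sigma=\rho_2\ot\dots\ot\rho_r$. The map
$$\Psi\colon M\to\End(V'),\quad a\mapsto\Tr_1\bigl(\rho_J(a^{\mathrm{tr}}\ot1)\bigr)$$
is completely positive with Choi matrix $\rho_J$. The minimality of $J$ gives $\Psi(1)=\sigma$, and the adjoint with respect to the trace forms satisfies $\Psi^*(1)=\tau$. As in \cite{Petz}, put
$$\Lambda(a)=\sigma^{-1/2}\Psi(a)\sigma^{-1/2},\qquad
\Lambda'(b)=\tau^{-1/2}\Psi^*(b)\tau^{-1/2}.$$
These maps are unital and completely positive. They are adjoint to each other for the inner products $\Tr(\tau^{1/2}a^*\tau^{1/2}a')$ and $\Tr(\sigma^{1/2}b^*\sigma^{1/2}b')$. Hence $\Phi=\Lambda'\Lambda$ is selfadjoint and positive semidefinite, it has the same rank as $\Lambda$, and it preserves the faithful state $\omega(a)=\Tr(\tau a)$. Unital completely positive maps do not increase the operator norm, so the eigenvalues of $\Phi$ lie in $[0,1]$. By Lemma \ref{basic}(2), the maps $\Lambda^{\ot n}$ and $\Phi^{\ot n}$ are $G_n$-equivariant.

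Let $A$ be the fixed space of $\Phi$. For $a\in A$, the Kadison--Schwarz inequality gives $\Phi(a^*a)-a^*a\ge0$. As $\omega$ vanishes on this element, $a^*a\in A$. By polarization $A$ is a subalgebra. It is invariant because $A^{\ot n}$ is the fixed space of $\Phi^{\ot n}$.

Suppose $A=\C$. If $\Lambda$ had rank $1$, then $\Psi(a)=\omega(a)\sigma$ and $\rho_J=\rho_1\ot\sigma$, against the choice of $J$. So the second largest eigenvalue $\lambda$ of $\Phi$ lies strictly between $0$ and $1$. If $F$ is its eigenspace then the $\lambda$-eigenspace of $\Phi^{\ot n}$ is $\sum_iF_{(i)}$. By Lemma \ref{local} the class would be local. Thus $A=M$, that is, $\Lambda'\Lambda=\mathrm{id}$.

\emph{Step 2: $r=2$.}
Suppose $r\ge3$. Write $\End(V')=M'\ot M''$, where $M'$ belongs to leg $2$ and $M''$ to the legs $3,\dots,r$. In what follows $\End(M)$ denotes all linear maps of $M$. Let $\cC$ be the set of all $x\in\End(M)$ such that
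$$\Lambda x=(x'\ot1)\Lambda=(1\ot x'')\Lambda\quad\text{for some }x'\in\End(M'),\ x''\in\End(M'').$$
This is an associative algebra with $1$. It is commutative, since $\Lambda$ is injective and $\Lambda xy=(x'\ot y'')\Lambda=\Lambda yx$ for $x,y\in\cC$.

Define $\cC_n$ in the same way from $\Lambda^{\ot n}$. The group $G_n$ acts on $M'^{\ot n}\ot M''^{\ot n}$ factor by factor, so its image in $\GL(M^{\ot n})$ normalizes $\cC_n$. Further,
$$\Lambda\cC=\Lambda\End(M)\ \cap\ (\End(M')\ot1)\Lambda\ \cap\ (1\ot\End(M''))\Lambda .$$
Passing to $\Lambda^{\ot n}$ replaces each of the three subspaces on the right by its $n$-th tensor power. Tensor powers commute with intersections of subspaces, so $\cC_n=\cC^{\ot n}$.

Let $e_0,\dots,e_\ell$ be the primitive idempotents of $\cC$. Since $\cC$ is a product of local algebras with residue field $\C$, the primitive idempotents of $\cC^{\ot n}$ are the $e_{\alpha_1}\ot\dots\ot e_{\alpha_n}$. They are permuted by $G_n$.

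Let $\omega'$ and $\omega''$ be the states of $M'$ and $M''$ with densities $\rho_2$ and $\sigma''=\rho_3\ot\dots\ot\rho_r$. As $J\setminus\{2\}$ is a proper subset of $J$, one has $\Tr_2\Psi(a)=\omega(a)\sigma''$, and hence
$$(\omega'\ot\mathrm{id})\Lambda(a)=\sigma''^{-1/2}\,\Tr_2\Psi(a)\,\sigma''^{-1/2}=\omega(a)1 .$$
As $\{1,2\}$ is a proper subset of $J$, likewise $(\mathrm{id}\ot\omega'')\Lambda(a)=\omega(a)1$. So $x=\omega(\cdot)1$ lies in $\cC$, with $x'=\omega'(\cdot)1$ and $x''=\omega''(\cdot)1$. This idempotent has rank $1$, so it is one of the $e_\alpha$, say $e_0$. Now Lemma \ref{decomp} with $W_\alpha=e_\alpha(M)$ contradicts the hypothesis on $\cG$.

\emph{Step 3: $\rho_J$ has rank $1$.}
Write $\Lambda(a)=\sum_ic_iac_i^*$ and $\Lambda'(b)=\sum_jc'_jb{c'_j}^*$. The matrices $c_i$ and $c'_j$ are square because $r=2$. The identity map has a Choi matrix of rank $1$, so all products $c'_jc_i$ are scalars. One of them is nonzero. Then the corresponding $c'_j$ is invertible and all $c_i$ are multiples of its inverse. Hence $\Psi(a)=cac^*$ for a single matrix $c$, and $\rho_J$ has rank $1$.
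\end{proof}

\section{Bravais groups}\label{secbrav}

In this section $\cG$ is primitive and neither local nor Clifford.

\subsection{The ideal of a class}\label{secideal}

For $B\le V^{\ot n}$ put $B^{t,t}=B^{\ot t}\ot\bar B^{\ot t}\cong\End(B^{\ot t})$. Let $\cT=V^{8,8}$, so that $\cT^{\ot n}=(V^{\ot n})^{8,8}$. Each $f\in\cT^{\ot n}$ defines a homogeneous polynomial $\varphi_f(T)=\langle f,T^{\ot n}\rangle$ on $\cT$. Let $I_n$ be the span of the $\varphi_{gf-f}$ with $g\in G_n$ and $f\in\cT^{\ot n}$. The identity
$$\varphi_{gf-f}\,\varphi_{f'}=\varphi_{(g\ot1)(f\ot f')-f\ot f'}$$
shows that $I=\bigoplus_{n\ge1}I_n$ is an ideal. Its zero set $X$ consists of the $T$ such that $G_n$ fixes $T^{\ot n}$ for all $n$. The $G_n$-fixed vectors of $\cT^{\ot n}$ are orthogonal to all $gf-f$. They are also symmetric, hence linear combinations of $n$-th powers. Therefore
\begin{equation}\label{perp}
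\varphi_f\in I\quad\Longrightarrow\quad f\text{ is orthogonal to all $G_n$-fixed vectors.}
\end{equation}
For each of the $16$ legs $i$, write $T\in\cT$ as a matrix with rows indexed by leg $i$, and let $\fa_i$ be the ideal generated by the $d\times d$ minors. The ideal $I$ need not be radical, but the next lemma confines this defect to the degenerate forms.

\begin{lemma}\label{ideal}
The following holds for all large $\nu$. If a polynomial $\varphi$ vanishes at the nondegenerate points of $X$ and lies in $I+\fa_i^\nu$ for every $i$, then $\varphi\in I$.
\end{lemma}
\begin{proof}
Let $T_0\in X$ be nondegenerate. By Theorem \ref{forms} it is a product of eight nondegenerate forms of degree $2$. Choosing one leg from each of them identifies $\cT$ with a space $\Hom(Y_1,Y_2)$ in which $T_0$ is invertible. Let $\beta_j$ be the representation of $G_n$ on $Y_j^{\ot n}$. Then $I$ is generated by the entries of the matrices $\beta_2(g)T^{\ot n}-T^{\ot n}\beta_1(g)$. After the substitution $T=T_0x$ these equations say that $x^{\ot n}$ commutes with $\beta_1(G_n)$ for all $n$. On the open set $\det x\ne0$ they define a subgroup scheme of $\GL(Y_1)$. Affine group schemes in characteristic $0$ are reduced by Cartier's theorem \cite[Section 11.4]{Wat}. So the scheme defined by $I$ is reduced near $T_0$. Consequently $\psi\varphi\in I$ for some polynomial $\psi$ with $\psi(T_0)\ne0$.

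Now fix a primary decomposition of $I$, and let $\mathfrak q$ be a component with radical $\mathfrak p$. If $\mathfrak p$ contains some $\fa_i$, then $\varphi\in I+\fa_i^\nu\subseteq\mathfrak q$ for all $\nu$ beyond a bound that depends only on $\mathfrak q$. Otherwise the irreducible zero set of $\mathfrak p$ contains a nondegenerate point $T_0$. Then $\psi\notin\mathfrak p$, and again $\varphi\in\mathfrak q$.
\end{proof}

From now on such a number $\nu\ge5$ is fixed.

\subsection{Recovering the groups}

Let $B\le V^{\ot n}$ be stable under $G_n$ and under $u^{\ot n}$ for all symmetries $u$. Let $L(B)$ be the group of unitary maps of $V^{\ot n}$ that commute with all symmetries and act trivially on $B^\perp$. By Lemma \ref{basic}(4) it fixes the $n$-th powers of the nondegenerate invariant forms of degree $2$. So it plays the role of a Bravais group.

The complex linear maps of $B$ that commute with all symmetries form a real algebra which is closed under adjoints. This is a product of matrix algebras over $\R$, $\C$ and the quaternions, and $L(B)$ is its unitary group. Thus $L(B)$ is a product of compact groups $\Or(a)$, $\Un(a)$ and $\Sp(a)$. On each irreducible submodule $W\le B$ it acts through one of these factors, as a maximal compact subgroup of $\Gamma_W=\Or(W)$, $\GL(W)$ or $\Sp(W)$. Let $L_0(B)\unlhd L(B)$ be the commutator subgroup of the identity component.

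Let $H_n$ be the closure of $[G_n,G_n]$. Scalars cancel in commutators, so $H_n$ commutes with all symmetries. Hence $H_n|_B\le L(B)|_B$.

\begin{prop}\label{bravais}
Suppose that
\begin{enumerate}
\item $\varphi_f\in I+\fa_i^\nu$ for all $f\in B^{8,8}$ and all legs $i$, and
\item each irreducible $L(B)$-submodule of $B$ has dimension at least $9$.
\end{enumerate}
Then $L_0(B)|_B\le H_n|_B$.
\end{prop}
\begin{proof}
Write $L=L(B)$ and $L_0=L_0(B)$. Let $f\in B^{8,8}$ be orthogonal to the $L$-fixed vectors of $B^{8,8}$, and hence to those of $\cT^{\ot n}$. By Theorem \ref{forms} and Lemma \ref{basic}(4), the latter include $T^{\ot n}$ for each nondegenerate $T\in X$. So $\varphi_f\in I$ by Lemma \ref{ideal}, and \eqref{perp} applies. Taking orthogonal complements shows that every $G_n$-fixed vector of $B^{8,8}$ is fixed by $L$. The same holds in $B^{2,2}$, as one sees by tensoring with copies of the identity of $B$.

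Since $G_n/H_n$ is compact and abelian, the $H_n$-fixed part of $B^{4,4}$ is spanned by eigenvectors $x$ of $G_n$. For such an $x$, the vector $x\ot\bar x\in B^{8,8}$ is fixed by $G_n$ and thus by $L$. So $x$ is an eigenvector of $L$, and it is fixed by the perfect group $L_0$. For an irreducible $L$-submodule $W\le B$ this yields
$$\End_{H_n}(W^{\ot4})\subseteq\End_{L_0}(W^{\ot4})=\End_{\Gamma_W}(W^{\ot4}).$$
The equality uses that $\SO(W)$ and $\Or(W)$ have the same invariants in $W^{\ot8}$ when $\dim W>8$. By Theorem \ref{GT}, $H_n|_W$ contains $L_0|_W$.

Let $\fh$ be the Lie algebra of $H_n|_B$. It is normalized by $G_n$. So the orthogonal projection of $\End(B)$ onto $\C\fh$ is a $G_n$-fixed vector of $B^{2,2}$, and hence it is fixed by $L$. Thus $\fh$ is an ideal in the Lie algebra of $L$. By the previous paragraph, it does not commute with any simple ideal of that algebra. Therefore it contains all of them.
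\end{proof}

Put $m=\nu d$ and $z=\delta^{\ot\nu}$, and let $\Delta\le V^{\ot m}$ be the span of the $S_m$-orbit of $z$. This is the irreducible $S_m$-module that belongs to the rectangle with $d$ rows and $\nu$ columns. The rectangle contains a $2\times5$ rectangle, so $\dim\Delta\ge42$. For each unitary or antiunitary $u$, the map $u^{\ot m}$ acts on $\Delta$ as a scalar or as a scalar times complex conjugation.

\begin{proof}[Proof of Theorem B]
Let $h\in\Un(V^{\ot k})$ commute with all symmetries. Put $n=k+m$ and let $B$ be the $G_n$-module generated by $V^{\ot k}\ot z$. It contains $V^{\ot k}\ot\Delta$. It is stable under the symmetries, because they normalize $G_n$ and stabilize $V^{\ot k}\ot z$.

Fix a leg $i$. Each element of $B^{8,8}$ is a linear combination of vectors $gf$, where $g\in G_n$ and $f$ has a vector $v\ot z$ in leg $i$ and standard basis vectors in the other legs. Now $\varphi_{gf}\equiv\varphi_f$ modulo $I$. Each of the $\nu$ factors $\delta$ of $z$ contributes a $d\times d$ minor as a factor of $\varphi_f$, so $\varphi_f\in\fa_i^\nu$. This is the first hypothesis of Proposition \ref{bravais}.

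Let $B_1$ be the $H_n$-module generated by $V^{\ot k}\ot\Delta$. Since $\Alt_m\le H_n$, each irreducible summand of $B_1$ receives a nonzero $\Alt_m$-homomorphism from $\Delta$. So it has dimension at least $21$. The same holds for the irreducible $H_n$-submodules of $B=\sum_{g\in G_n}gB_1$. This implies the second hypothesis.

The map $\hat h=h\ot zz^*+1\ot(1-zz^*)$ lies in $L(B)$. So does $\hat y=1\ot y$ for each real orthogonal map $y$ of $\Delta$ of determinant $1$, extended by the identity on $\Delta^\perp$. These $\hat y$ form a connected perfect group, so they lie in $L_0(B)$. Choose $y$ with $yz\perp z$. Then $\hat h\hat y\hat h^{-1}\hat y^{-1}$ lies in $L_0(B)$ and maps $v\ot z$ to $hv\ot z$. By Proposition \ref{bravais} it agrees on $B$ with an element of $G_n$. This proves the first part.

Now let $h$ be arbitrary and suppose $h\ot g$ commutes with all symmetries. One may assume that $d$ divides the arity of $g$. Realize $h\ot g$, then apply $1\ot g^{-1}$, and fill the factors on which $g$ acts with singlets. This realizes $h$. Conversely, let $g$ realize $h$ with $j$ singlets. Conjugation by a symmetry multiplies $g$ by a scalar. As the symmetry stabilizes $\C\delta^{\ot j}$, it multiplies $h$ by the same scalar. So it commutes with $h\ot g^{-1}$.
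\end{proof}

\begin{corollary}\label{encoded}
A primitive class that is neither local nor Clifford is encoded universal, with $R=\C$.
\end{corollary}
\begin{proof}
Choose a plane $E\le\Delta$ that is orthogonal to its complex conjugate $\bar E\le\Delta$, and take $E\ot z\le V^{\ot2m}$ as the code. Let $y\in\Un(E^{\ot n})$. Let $h$ act as $y$ on $E^{\ot n}$, as $\bar y$ on $\bar E^{\ot n}$, and trivially on their orthogonal complement in $V^{\ot mn}$. Then $h$ is real and trivial on $(\Delta^{\ot n})^\perp$, so it commutes with all symmetries. By Theorem B it is realized with one of the $n$ copies of $z$.
\end{proof}

\section{The maximal classes}\label{secmax}

Theorem A follows from the next two propositions.

\begin{prop}
A non-universal class $\cG$ lies in a class of one of the types 1--7.
\end{prop}
\begin{proof}
Suppose $\cG$ lies in none of them. Then $0$ and $V$ are the only invariant subspaces.

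The unitary symmetries modulo $\T$ form a compact Lie group. If it were nontrivial, it would contain an element of prime order, which gives type 6. So the square of an antiunitary symmetry would be a scalar, hence $\pm1$, which gives type 7. Thus all symmetries lie in $\T$.

Let $A$ be an invariant subalgebra. Its center defines a decomposition $V=V_1\perp\dots\perp V_q$ such that $G_n$ permutes the spaces $V_{x_1}\ot\dots\ot V_{x_n}$. The sum of the $V_x$ of largest dimension is an invariant subspace, so all $V_x$ have the same dimension. Since type 2 is excluded, $q=1$. So $A$ is a full matrix algebra, and since type 3 is excluded, $A$ is $\C$ or $M$. Hence $\cG$ is primitive.

The class is not Clifford, by type 5. If it were local then $V=(\C^2)^{\ot m}$, by type 4. But $\SU(2)$ commutes with an antiunitary map $j$ of $\C^2$, and $j^{\ot m}$ would be a symmetry. So Section \ref{secbrav} applies.

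By Lemma \ref{basic}(3), the zero set of $I+\fa_i^\nu$ is $\{0\}$ for each $i$. By the Nullstellensatz these ideals contain all homogeneous polynomials of large degree. Hence Proposition \ref{bravais} applies to $B=V^{\ot n}$ for large $n$, with $L(B)=\Un(V^{\ot n})$. It shows that $G_n$ contains $\SU(V^{\ot n})$. So $\cG$ is universal.
\end{proof}

\begin{prop}
The classes of types 1--7 are not universal, and each inclusion $\cG\le\cG'$ between two of them is an equality.
\end{prop}
\begin{proof}
In type 6, each of the $p$ eigenspaces of $u^{\ot n}$ has dimension $(1/p+o(1))d^n$, because $|\Tr u^j|<d$ for $0<j<p$. The identity component of $G_n$ is the product of the unitary groups of these spaces. In type 7, $G_n$ is $\T$ times a compact orthogonal or symplectic group. So $\dim G_n$ grows as follows.
$$
\begin{array}{c|c|c|c|c|c|c}
\text{type}&1&2,\,3&4&5&6&7\\ \hline
\dim G_n&\sim d^{2n}&\ge d^n\text{ and }o(d^{2n})&\Theta(n)&1&\sim d^{2n}/p&\sim d^{2n}/2
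\end{array}
$$
Type 1 is reducible, so none of the classes is universal. Now let $\cG\le\cG'$ and let $n$ be large.

\emph{Suppose $\cG'$ has type 1}, with subspace $U'$. Then $U'^{\ot n}$ is a nonzero $G_n$-submodule of dimension $o(d^n)$. This rules out type 6 for $\cG$, and the types 2--5 and 7 are irreducible. In type 1 the only such submodule is $U^{\ot n}$, so $U=U'$.

\emph{Suppose $\cG'$ has type 2 or 3.} Then $\cG'$ is determined by an invariant subalgebra other than $\C$ and $M$, which is commutative or simple respectively. By the table $\cG$ has one of the types 2--5. It suffices to list the subalgebras that $G_1$ normalizes.

In type 2, let $D$ be the span of the projections onto the $V_x$. The $G_1$-module $M$ is the sum of
$$\C,\qquad D\cap\fsl(V),\qquad\bigoplus_x\fsl(V_x),\qquad\bigoplus_{x\ne y}\Hom(V_x,V_y).$$
Those which are nonzero are irreducible and pairwise nonisomorphic. So $D$ and its centralizer are the only candidates, and $\cG'=\cG$.

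In the types 3 and 4 write $V=U_1\ot\dots\ot U_m$. Under $\prod_j\Un(U_j)$, the space $M$ is the sum of the pairwise nonisomorphic irreducible modules $\bigotimes_{j\in J}\fsl(U_j)$ with $J\subseteq\{1,\dots,m\}$. Such a module generates the algebra $\bigotimes_{j\in J}\End(U_j)$. In type 3 this leaves $\End(U_1)$ and $\End(U_2)$, so $\cG'=\cG$. In type 4 the permutations of the factors leave no candidate.

In type 5 the group $G_k$ is irreducible on $\fsl(V^{\ot k})$ for every $k$, so again there is no candidate. Indeed, the lines spanned by the nonscalar Pauli matrices afford distinct characters of the Pauli group, and $G_k$ permutes them transitively through the finite symplectic group.

\emph{Suppose $\cG'$ has type 4 or 5.} By the table so does $\cG$. If $\cG'$ has type 5, then so does $\cG$, and the groups have the same orders modulo $\T$. If $\cG'$ has type 4, then the complexified Lie algebra of $G'_n$ is a $G_n$-submodule of $M^{\ot n}$ of dimension $\Theta(n)$. This is impossible if $\cG$ has type 5. If $\cG$ has type 4, the irreducible $G_n$-submodules of $M^{\ot n}$ are obtained by summing the modules above over all $j$-element sets $J$ of factors, for $0\le j\le mn$. Their dimensions $\binom{mn}{j}((\dim U)^2-1)^j$ are at least $\binom{mn}{2}$ for $j\ge2$. So $G_n$ and $G'_n$ have the same Lie algebra. Its simple ideals determine the factorization of $V$.

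\emph{Suppose $\cG'$ has type 6 or 7}, defined by $u'$. By the table $\cG$ does not have type 1. The map $u'^{\ot n}$ commutes with the closure $H_n$ of $[G_n,G_n]$. In the types 2--5 this is impossible, because $H_n$ is irreducible and contains a nonreal scalar:
\begin{itemize}
\item In type 2 it contains the special unitary groups of the summands of $V^{\ot n}$, their even permutations, and all diagonal unitary matrices of determinant $1$ in a suitable basis.
\item In the types 3 and 4 it contains the tensor product of the groups $\SU(U_j^{\ot n})$, respectively of $mn$ copies of $\SU(U)$ with $\dim U\ge3$.
\item In type 5, $\T H_n$ contains the Pauli group and $\zeta_p$ is a commutator. If $p=2$, put $s=\mathrm{diag}(1,-1)$. Then $is$ is a commutator of the shift and $\mathrm{diag}(1,i)$. The matrices $is\ot1$, $1\ot is$ and $is\ot s$ are conjugate under Clifford gates, and their product is $-i$.
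\end{itemize}
If $\cG$ has type 7, then $H_n$ is irreducible. So $u'$ is antiunitary and $u^{-1}u'\in\T$.

Finally let $\cG$ have type 6. Then $H_n$ contains the special unitary groups of the eigenspaces of $u^{\ot n}$, and in particular elements with nonreal trace. So $u'$ is unitary, and $u'^{\ot n}$ is a scalar on each of these eigenspaces. It follows that $u'$ is a scalar on each eigenspace of $u$. Rescale $u$ and $u'$ so that both fix some $v_0\ne0$. Choose $v\ne0$ with $uv=\zeta v$ and $\zeta\ne1$, and let $u'v=\lambda v$. If $uw=\zeta^jw$ with $1\le j\le p$, then $w\ot v_0^{\ot(n-1)}$ and $v^{\ot j}\ot v_0^{\ot(n-j)}$ lie in the same eigenspace of $u^{\ot n}$. Hence $u'w=\lambda^jw$. Taking $w=v_0$ gives $\lambda^p=1$. So $u'$ is a nonscalar power of $u$, and $\cG'=\cG$.
\end{proof}

\section{Imprimitive classes}\label{secimp}

Given $V=V_1\perp\dots\perp V_q$ and a word $w=x_1\dots x_n$ in the letters $1,\dots,q$, the space $V_w=V_{x_1}\ot\dots\ot V_{x_n}$ is called a \emph{block}.

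\begin{definition}\label{deftame}
A \emph{frame} of $V$ is a decomposition $V=V_1\perp\dots\perp V_q$ together with a factorization of each $V_x$ into tensor factors of dimension at least $2$ (none if $\dim V_x=1$). Each factor is either declared \emph{free}, or identified with some $\C^p$ and called a \emph{Pauli factor}.

For a word $w$, let $\cF_w$ be the set of algebras $\End(U)\le\End(V_w)$, where $U$ runs through the free factors of $V_w$. Let $P_w\le\Un(V_w)$ be generated by $\T$ and the Pauli groups of the Pauli factors of $V_w$.

A class is \emph{tame} if there is a frame such that each gate maps each block $V_w$ onto a block $V_{w'}$, and in doing so conjugates $\cF_w$ to $\cF_{w'}$ and $P_w$ to $P_{w'}$.
\end{definition}

\begin{example}
Let $\C^3=\C\perp\C^2$, where $\C^2$ is a Pauli factor. Each position is then either empty or holds a qubit. A tame gate permutes the patterns of occupied positions, keeping the number of qubits fixed, and applies to the qubits a Clifford gate that depends on the pattern.
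\end{example}

\begin{proof}[Proof of Theorem C]
Let $D$ be maximal among the commutative invariant subalgebras, and let $V=V_1\perp\dots\perp V_q$ be the corresponding decomposition. The gates permute the blocks. Put $\tilde V=V_1\ot\dots\ot V_q\le V^{\ot q}$. If $\dim\tilde V=1$ then $\cG$ is tame. Otherwise let $\tilde G_n$ be the group induced on $\tilde V^{\ot n}$ by its stabilizer in $G_{qn}$. This defines a class $\tilde\cG$ on $\tilde V$. Two kinds of gates link it to $\cG$.

First, $\tilde G_2$ contains the map $s_x$ that exchanges the two factors $V_x$. Write $a\in\End(\tilde V)$ as a shortest sum $\sum_ia_i\ot b_i$, where $a_i\in\End(V_x)$ and $b_i$ acts on the other factors. Then
\begin{equation}\label{split}
s_x(a\ot1)s_x=\sum_i(1\ot b_i)\ot(a_i\ot1).
\end{equation}
Secondly, suppose $g\in G_n$ induces $h\colon V_w\to V_{w'}$. Then $g\ot g^{-1}$, followed by the exchange of the two halves, induces the map $t\colon v\ot v'\mapsto h^{-1}v'\ot hv$ of $V_{ww'}$. It satisfies
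\begin{equation}\label{transport}
t(a\ot1)t^{-1}=1\ot hah^{-1}\quad\text{for all }a\in\End(V_w).
\end{equation}
Choose a word $w''$ such that all letters occur equally often in $ww'w''$. Up to the order of the factors, the map $t\ot1$ of $V_{ww'w''}$ is a gate of $\tilde\cG$.

Let $\tilde A$ be a commutative invariant subalgebra for $\tilde\cG$. By \eqref{split}, $\tilde A=A_1\ot\dots\ot A_q$ with $A_x\le\End(V_x)$. Put $A_w=A_{x_1}\ot\dots\ot A_{x_n}$. By \eqref{transport}, $hA_wh^{-1}\subseteq A_{w'}$ for each $h$ as above. So $A_1\oplus\dots\oplus A_q\supseteq D$ is invariant for $\cG$, and $\tilde A=\C$ by the choice of $D$.

Thus every invariant subalgebra for $\tilde\cG$ has center $\C$ and is a full matrix algebra. Choose a minimal one different from $\C$, pass to its centralizer, and repeat. This gives $\tilde V=U_1\ot\dots\ot U_s$, where each $\End(U_j)$ is minimal among the invariant subalgebras different from $\C$. Each $g\in\tilde G_n$ is a product $g_1\ot\dots\ot g_s$ with $g_j\in\Un(U_j^{\ot n})$. The $g_j$ that occur form a primitive class $\cG_j$ on $U_j$.

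Suppose some $\cG_j$ is neither local nor Clifford. Corollary \ref{encoded} gives a code $\C^2\le U_j^{\ot m}$. With $R=\bigotimes_{i\ne j}U_i^{\ot m}$, the subspace $\C^2\ot R\le\tilde V^{\ot m}\le V^{\ot qm}$ shows that $\cG$ is encoded universal.

Suppose now that each $\cG_j$ is local or Clifford. Let $\cF$ be the set of endomorphism algebras of the tensor factors of those $U_j$ for which $\cG_j$ is local. Let $P$ be generated by $\T$ and the Pauli groups of the other $U_j$. Then $\tilde G_n$ normalizes $P^{\ot n}$ and permutes the algebras $F_{(i)}$ with $F\in\cF$.

For $a\in P$, the element \eqref{split} lies in $P^{\ot2}$. So the sum has a single term, and $P=P_1\ot\dots\ot P_q$ with $\T\le P_x\le\Un(V_x)$. For $F\in\cF$, the algebra $s_x(F\ot1)s_x$ acts on just one of the two copies of $\tilde V$. By \eqref{split}, $F$ either commutes with $\End(V_x)$ or lies in it. So $\cF$ is the union of the sets $\cF_x=\{F\in\cF\mid F\le\End(V_x)\}$.

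Together $\cF_x$ and $P_x$ generate $\End(V_x)$. The group $P_x$ has center $\T$, and $P_x/\T$ is abelian of squarefree exponent. Hence $P_x$ acts as a tensor product of Pauli groups on the factor of $V_x$ complementary to $\cF_x$. This defines a frame of $V$. Applying \eqref{transport} to $h$ and to $h^{-1}$ shows that $h$ conjugates $\cF_w$ to $\cF_{w'}$ and $P_w$ to $P_{w'}$. So $\cG$ is tame.

It remains to show that the two cases exclude each other. Let $\cG$ be tame. The identity component of $G_n$ stabilizes each block $V_w$, normalizes each member of $\cF_w$ and centralizes $P_w$. So it acts on $V_w$ by tensor products of unitary maps of the free factors. Hence the Lie algebra of $G_n$ embeds into a direct sum of copies of $\mathfrak u(d)$. If $\cG$ were also encoded universal, a closed subgroup of $G_{mn}$ would map onto $\Un(2^n)/\T$. Then $\mathfrak{su}(2^n)$ would embed into $\mathfrak u(d)$ for all $n$, which is false. Finally, a class in which all $G_n/\T$ are finite is clearly not encoded universal.
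\end{proof}

\begin{remark}
A frame gives rise to a basis of $V$ that consists of product bases of the $V_x$, with the standard basis on each Pauli factor. Fix a finite set of gates of a tame class, and let the input and the measurement refer to this basis. During a circuit the word $w$ changes deterministically, the free factors stay in a product state, and the Pauli factors stay in a stabilizer state. So the stabilizer formalism \cite{Got} simulates such circuits in classical polynomial time. In the other case of Theorem C, a quantum circuit is carried out gate by gate on the code, provided that code states can be prepared and measured on blocks of fixed length.
\end{remark}

\end{document}
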